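\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sH}{\mathcal H}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fD}{\mathfrak D}
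\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Eis}{\mathrm{Eis}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{Motives of stacks with non-affine stabilizers and irregular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integral motivic cohomology of smooth algebraic stacks in characteristic zero, without assuming that the stabilizers are affine. With finite coefficients, the motive of such a stack is built from colimits of motives of stacks with affine stabilizers. Integrally, new relations appear. On the stack of irreducible prestable curves of genus one, we show that the tautological boundary class of codimension $n+1$ has order exactly the numerator of $\zeta(-1-n)$, for every even $n\geq 2$. Thus a prime $p\geq 5$ is irregular if and only if the tautological ring of this stack has $p$-torsion.
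\end{abstract}

\maketitle

\section{Introduction}

The motive of a smooth algebraic stack is usually studied by comparing the stack with schemes. Deshmukh and Hall \cite{DH}, extending \cite{CDH}, showed that such a comparison always exists: every algebraic stack has a smooth-Nisnevich covering by a scheme, and the \v{C}ech nerve of this covering has the motivic homotopy type of the stack. So every smooth stack $\sX$ has integral motivic cohomology groups $H^{a,b}(\sX)$ with Gysin sequences, and a Chow ring $\CH^i(\sX)=H^{2i,i}(\sX)$.

The tools for computing with these groups require affine stabilizers. This is true of the bounded coverings and the compactly supported motives of \cite{DH}, and also of Kresch's intersection product \cite{Kresch}. The most familiar stack that is left out is the stack $\fM_{1,0}$ of prestable curves of genus one. For this reason it is the one case excluded from the theory of tautological rings of prestable curves in \cite{BaeSchmitt}.

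In this paper we prove two general results that hold for non-affine stabilizers, and we determine the integral tautological ring of the irreducible locus of $\fM_{1,0}$. We begin with this computation.

\begin{definition}
Let $\fM\subset\fM_{1,0}$ be the open substack of irreducible curves. Let $\fM^\circ\subset\fM$ be the locus of smooth curves, and let $i\colon\fD\to\fM$ be the divisor of nodal curves. Gluing $0$ to $\infty$ in $\mathbb P^1$ gives an \'etale double cover $\nu\colon B\G_m\to\fD$. Let $\psi\in\CH^1(B\G_m)$ be the class of the cotangent line at $0$, and let $\lambda\in\CH^1(\fM)$ be the Hodge class. For even $n\geq2$ put
\[
\xi_n=i_*\nu_*(\psi^n)\in\CH^{n+1}(\fM),
\]
and let $N_n>0$ be the numerator of $\zeta(-1-n)=-B_{n+2}/(n+2)$.
\end{definition}

The same formula gives $24\lambda$ for $n=0$ and gives zero for odd $n$.

\begin{theorem}\label{T:main}
Let $k$ be a field of characteristic zero, and let $n\geq2$ be even.
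\begin{enumerate}
\item The class $\xi_n\in\CH^{n+1}(\fM)$ has order exactly $N_n$.
\item Its image in $H^{2n+2}(\fM_{\bar k},\Z_\ell(n+1))$ is zero for every prime $\ell$.
\item The subring $R^*(\fM)\subset\CH^*(\fM)$ generated by $\lambda$ and all the $\xi_n$ is
\[
R^*(\fM)=\Z[\lambda]/(24\lambda^2)\ \oplus\bigoplus_{n\geq2\ \mathrm{even}}(\Z/N_n)\,\xi_n,
\qquad \lambda\xi_n=\xi_n\xi_{n'}=0 .
\]
\end{enumerate}
\end{theorem}

For example, $\xi_2$, $\xi_4$, $\xi_6$, $\xi_8$ and $\xi_{12}$ vanish, while $\xi_{10}$ has order $691$ and $\xi_{14}$ has order $3617$. This torsion persists on the whole stack of prestable curves.

\begin{corollary}\label{C:irregular}
A prime $p\geq5$ is irregular if and only if $R^*(\fM)$ has an element of order $p$. Moreover, if $p>n+1$ and $p^v$ divides $N_n$, then $\CH^{n+1}(\fM_{1,0})$ has an element of order $p^v$.
\end{corollary}

The singular cohomology of $\fM^\circ$ was studied by Taelman \cite{Taelman}, who describes it in terms of modular forms. That $\xi_n$ should vanish rationally is predicted by Mumford's Riemann--Roch formula for the Hodge bundle \cite{Mumford}. It is also the counterpart on $\fM$ of the existence of Beilinson's Eisenstein symbol \cite{Beilinson}. We use neither result, and the new content of Theorem \ref{T:main} is the exact integral order. For the lower bound we use Harder's theorem on the denominator of the Eisenstein class \cite{Harder,BekkiSakamoto}. The upper bound shows that, up to a factor of $2$, Harder's denominator is attained by an integral \emph{motivic} class (Remark \ref{R:Eis}). For integral Eisenstein classes in \'etale cohomology, see \cite{Kings}.

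The upper bound starts from the familiar idea that a torsion line bundle becomes trivial in $K$-theory once its order is inverted; compare the bound on the order of $\lambda_g$ in \cite{EvdG}. To apply it on $\fM$ we need to push forward along the universal curve, which has no relatively ample line bundle. The following result makes this possible.

\begin{theorem}\label{T:continuity}
Let $\pi\colon\sY\to\sX$ be a flat, proper, representable morphism of smooth stacks, with fibers of dimension at most $d$. Suppose that $\sX$ has a smooth-Nisnevich covering, with \v{C}ech nerve $X_\bullet$, such that all $X_q$ and $X_q\times_\sX\sY$ are disjoint unions of quasi-projective varieties. If $x_1,\dots,x_e\in K_0(\sY)$ have rank zero, then
\[
c_j\bigl(\pi_*(x_1\cdots x_e)\bigr)=0\quad\text{in }\CH^j(\sX)\qquad\text{for }0<j<e-d .
\]
\end{theorem}

Our other general result, which is independent of the preceding ones, says how much of the theory for affine stabilizers survives for arbitrary stabilizers.

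\begin{theorem}\label{T:approx}
Let $\sX$ be a smooth stack of finite type. There are a dense open substack $\sU\subset\sX$ and a sequence $\sP_1\to\sP_2\to\cdots$ of stacks with affine stabilizers, each smooth, proper and representable over $\sU$, such that
\[
\colim_r M(\sP_r)\otimes\Z/m\ \simeq\ M(\sU)\otimes\Z/m\qquad\text{for all }m\geq1 .
\]
Moreover, $H^{a,b}(\sX,\Z/m)=0$ for $a\geq2b+2$, and $H^{a,b}(\sX)$ is a $\Q$-vector space for $a\geq 2b+3$.
\end{theorem}

No vanishing of this kind holds with rational coefficients (Example \ref{E:BA}). We do not know whether $2b+2$ can be lowered to $2b+1$.

\medskip
\noindent\textbf{Conventions.} The base field $k$ has characteristic zero. A \emph{smooth stack} is a quasi-separated algebraic stack that is smooth over $k$. Its motive $M(\sX)\in\mathbf{DM}^{\mathit{eff}}(k,\Z)$ is the Nisnevich motive of \cite{DH}. We put $H^{a,b}(\sX,\Lambda)=\mathrm{Hom}(M(\sX),\Lambda(b)[a])$ and omit $\Lambda$ when it is $\Z$. We write $K_0(\sX)$ for the Grothendieck group of perfect complexes. If $\sX$ is smooth of finite type, this is also the Grothendieck group of coherent sheaves. Limits and colimits of spaces, spectra and motives are homotopy limits and colimits.

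\section{Chern classes and proper pushforward}\label{S:chern}

We regard a smooth stack $\sX$ as a Nisnevich sheaf of spaces on $Sm/k$. If $F$ is a Nisnevich sheaf of spectra, we write $F(\sX)$ for the limit of the $F(U)$ over all smooth varieties $U\to\sX$. By \cite[\S3]{DH}, $F(\sX)=\Tot F(X_\bullet)$ for the \v{C}ech nerve of any smooth-Nisnevich covering. We use three standard facts.

\smallskip
(G) Let $i\colon\sZ\to\sX$ be a smooth closed substack of codimension $c$. Deformation to the normal bundle identifies $\sX/(\sX\smallsetminus\sZ)$ with the Thom space of that bundle. Indeed, the deformation space commutes with smooth base change, so this follows from \cite{MV} by descent. We obtain Gysin isomorphisms
\[
H^{a,b}_\sZ(\sX)\simeq H^{a-2c,b-c}(\sZ),
\]
and hence maps $i_*$ and long exact sequences. They are linear over $H^{*,*}(\sX)$ and compatible with transverse pullback and with $\ell$-adic realization. The composite $i^*i_*$ is multiplication by the top Chern class of the normal bundle.

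\smallskip
(Q) The motivic cohomology of a smooth quotient stack is computed in each weight by Totaro's approximating varieties \cite{Totaro}, as one sees from (G). So its Chow ring is that of \cite{EG}, and $H^{a,b}(-,\Lambda)$ vanishes for $a>2b$. A stack of finite type with affine stabilizers is stratified by quotient stacks (\cite[Prop.~3.5.9]{Kresch}, \cite[Prop.~2.6]{HR}). By (G), the same vanishing holds for all such smooth stacks.

\smallskip
(C) The space $\Omega^\infty K$ is motivically equivalent to $\Z\times B\mathrm{GL}$ \cite{MV}. The universal Chern classes are therefore pointed maps $c_j\colon\Omega^\infty K\to K(\Z(j),2j)$ that satisfy the Whitney formula. They define Chern classes on $K_0(\sX)$, and Chern classes with supports for perfect complexes with supports. We write $s_r$ for the $r$-th Newton polynomial in the Chern classes, with $s_0$ the rank.

\smallskip
We record a case of Riemann--Roch without denominators.

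\begin{lemma}\label{L:RR}
Let $i\colon\sZ\to\sX$ be a smooth divisor with trivial normal bundle in a smooth stack, and suppose that $\sZ$ is a quotient stack. Then $c_{r+1}(i_*z)=(-1)^r\,i_*s_r(z)$ for all $z\in K_0(\sZ)$ and $r\geq0$.
\end{lemma}

\begin{proof}
We prove the identity in cohomology with supports in $\sZ$. Push $z$ forward from $\sZ\times\A^1$ to the deformation space. By (G), this reduces us to the case of $\sZ\times\{0\}\subset\sZ\times\mathbb P^1$. There we may forget supports, since doing so is injective, and by (Q) we may assume that $\sZ$ is a variety. Now $i_*z=z\cdot(1-\sO(-1))$. If $z$ is a line bundle with first Chern class $l$, and $h=c_1(\sO(1))$, then
\[
c(i_*z)=\frac{1+l}{1+l-h}=1+\frac{h}{1+l}.
\]
Since $h^2=0$, the splitting principle finishes the proof.
\end{proof}

Next we recall Levine's homotopy coniveau tower \cite{Levine}. For a smooth variety $U$, put
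\[
K^{(p)}(U)=\Bigl|\,[r]\mapsto\colim_W K_W(U\times\Delta^r)\Bigr| ,
\]
where $W\subset U\times\Delta^r$ runs through the closed subsets that meet every face in codimension at least $p$. This is a presheaf for smooth morphisms, and it maps to $|K(U\times\Delta^\bullet)|\simeq K(U)$. Let $f_pK\to K$ be the $p$-effective cover of $K$ in the $S^1$-stable motivic homotopy category. Levine proves the following two statements \cite[\S\S4, 6 and 7]{Levine}.
\begin{itemize}
\item[(L1)] On smooth quasi-projective varieties and smooth morphisms, the presheaves $K^{(p)}$ and $f_pK$ are equivalent, compatibly with their maps to $K$.
\item[(L2)] The rank map identifies the cofiber of $f_1K\to K$ with the constant sheaf $\Z$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:continuity}]
By (L2), the image of each of $x_1,\dots,x_e$ in $\pi_0K(\sY)$ lifts to $\pi_0(f_1K)(\sY)$. The spectrum $(f_1K)^{\otimes e}$ is $e$-effective, so its multiplication map to $K$ factors through $f_eK$. Hence $x=x_1\cdots x_e$ lifts to $\pi_0(f_eK)(\sY)$.

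Put $Y_q=X_q\times_\sX\sY$. A totalization can be computed from the face maps alone, and the face maps of $X_\bullet$ and $Y_\bullet$ are smooth. So by (L1), $x$ lifts to $\pi_0\Tot K^{(e)}(Y_\bullet)$. Here presheaves are extended to disjoint unions by taking products.

Since $\pi$ is flat, $R\pi_*$ commutes with the pullbacks along the structure maps of $X_\bullet\times\Delta^\bullet$. If $W\subset Y_q\times\Delta^r$ meets all faces in codimension at least $e$, then $\pi(W)$ meets all faces in codimension at least $e-d$. Thus $R\pi_*$ induces a map $K^{(e)}(Y_\bullet)\to K^{(e-d)}(X_\bullet)$, and $\pi_*x$ lifts to $\pi_0\Tot K^{(e-d)}(X_\bullet)$.

It remains to see that for $0<j<p$ the composite
\[
\Omega^\infty K^{(p)}(U)\longrightarrow\Omega^\infty K(U)\xrightarrow{\ c_j\ }\Omega^\infty R\Gamma(U,\Z(j)[2j])
\]
is null, naturally for smooth morphisms of $U$. The spectrum $K_W(U\times\Delta^r)$ is the $G$-theory of $W$, so it is connective. Hence $\Omega^\infty$ commutes with the colimits that define $K^{(p)}(U)$. Because $c_j$ is a pointed map of presheaves, the composite factors naturally through
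\[
\Bigl|\,[r]\mapsto\colim_W\Omega^\infty R\Gamma_W(U\times\Delta^r,\Z(j)[2j])\Bigr| .
\]
This space is contractible, since motivic cohomology of weight $j$ with supports in codimension greater than $j$ vanishes.
\end{proof}

\section{Approximation by stacks with affine stabilizers}\label{S:approx}

The following example shows why Theorem \ref{T:approx} has finite coefficients.

\begin{example}\label{E:BA}
Let $A\neq0$ be an abelian variety. The Poincar\'e bundle defines a $\G_m$-gerbe on $BA\times A^\vee$. Since $\Q(1)[1]=\G_m\otimes\Q$ satisfies \'etale descent, it gives a class $z\in H^{3,1}(BA\times A^\vee,\Q)$. The geometric $\ell$-adic cohomology of $BA$ is the symmetric algebra on $H^1(A)$, placed in degree $2$, and the realization of $z$ is the Weil pairing. So the product of the $r$ pullbacks of $z$ is a nonzero element of $H^{3r,r}(BA\times(A^\vee)^r,\Q)$, for every $r$.
\end{example}

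The next lemma rests on Mattuck's observation that the origin of a Jacobian is a Chern class of a Picard bundle.

\begin{lemma}\label{L:jacobian}
Let $U$ be a smooth affine variety. Let $C\to U$ be a smooth projective family of geometrically connected curves with a section, and let $J$ be its Jacobian. Given $m\geq1$, the endomorphism $[N]-[0]$ of $M(J)$ is divisible by $m$ for all sufficiently divisible $N$.
\end{lemma}

\begin{proof}
We may assume that the genus $g$ is positive. Put $T=J\times_UJ$. Gysin pullback along the first projection, cap product, and pushforward along the second projection give a homomorphism $\CH^g(T)\to\mathrm{End}(M(J))$. By the projection formula \cite{Deglise}, it sends the graph $\Gamma_N$ of $[N]$ to $[N]$. So it suffices to show that $[\Gamma_N]\equiv[\Gamma_0]$ modulo $m$.

Let $L$ be the universal line bundle on $C\times_UJ$, rigidified along the section, and let $q$ denote the projection along $C$. Represent $Rq_*L$ by a map $E_0\to E_1$ of vector bundles. The scheme where this map drops rank is supported on the zero section. It is reduced, because $H^0(\sO)\otimes H^0(\omega)\to H^0(\omega)$ is onto on each fiber of $C$. By Porteous's formula \cite[Thm.~14.4]{Fulton}, the zero section has class $c_g(-q_*L)$. Pulling back along $(a,b)\mapsto b-Na$ gives
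\[
[\Gamma_N]=c_g\bigl(-q_*(L_2\otimes L_1^{-N})\bigr),
\]
where $L_1$ and $L_2$ are the two pullbacks of $L$ to $C\times_UT$.

The class $L_1^{-1}-1\in K_0(C\times_UT)$ is nilpotent. So, given $M\geq1$, the binomial theorem shows that $L_1^{-N}-1$ is divisible by $M$ when $N$ is sufficiently divisible. For the same reason, if $M$ is sufficiently divisible then $c(Mz)=c(z)^M\equiv1$ modulo $m$ for all $z\in K_0(T)$. The congruence follows.
\end{proof}

\begin{proposition}\label{P:torsor}
Let $\sU$ be a smooth stack, $A\to\sU$ an abelian scheme and $\sP\to\sU$ an $A$-torsor. Put $\sP_r=\sP/A[r!]$. Then $\colim_rM(\sP_r)\otimes\Z/m\to M(\sU)\otimes\Z/m$ is an equivalence.
\end{proposition}

\begin{proof}
For a smooth variety $U\to\sU$, let $\Phi(U)$ be the cone of the corresponding map for the torsor $\sP\times_\sU U$. Colimits of sheaves commute with base change, so it suffices to prove that $\Phi(U)=0$ for all $U$. If $Z\subset U$ is smooth and closed of codimension $c$, with trivial normal bundle, then (G) gives a triangle
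\[
\Phi(U\smallsetminus Z)\to\Phi(U)\to\Phi(Z)(c)[2c].
\]
By stratifying $U$, we are therefore free to replace $U$ by any sufficiently small affine open subset.

Generically $\sP$ has finite order, so we may assume that some $\sP_{r_0}$ has a section. From that point on, the sequence is $A\xrightarrow{r_0+1}A\xrightarrow{r_0+2}\cdots$. The generic fiber of $A$ is a quotient of the Jacobian of a smooth curve through the origin \cite[\S10]{Milne}. By Poincar\'e reducibility, we may assume that there are a Jacobian $J$ as in Lemma \ref{L:jacobian} and homomorphisms $A\to J\to A$ whose composite is multiplication by a positive integer. This multiplication acts invertibly on the colimit. So $\Phi(U)$ is a retract of the analogous cone for $J$. By Lemma \ref{L:jacobian}, long enough composites of transition maps vanish on the kernel of the split surjection $M(J)\otimes\Z/m\to M(U)\otimes\Z/m$. Hence the cone for $J$ is zero.
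\end{proof}

\begin{proof}[Proof of Theorem \ref{T:approx}]
We may assume that $\sX$ is connected. A dense open substack $\sU$ is a gerbe over a smooth affine variety $S$ \cite[Tag 06RC]{Stacks}. After shrinking $S$, the gerbe becomes neutral over a finite \'etale cover $S'\to S$. Apply Chevalley's theorem to the identity component of the generic stabilizer, and shrink again. We obtain a finite \'etale surjection $\sV=B_{S'}G\to\sU$ and an exact sequence of smooth group schemes
\[
1\to H\to G\to A_0\to1,
\]
with $H$ affine and $A_0$ abelian.

The morphism $B_{S'}H\to\sV$ is an $A_0$-torsor. Its Weil restriction $\sP$ along $\sV\to\sU$ is a torsor under an abelian scheme over $\sU$. The counit $\sP\times_\sU\sV\to B_{S'}H$ is representable, so its source has affine stabilizers. This source is a finite \'etale cover of every $\sP_r$. Hence the $\sP_r$ have affine stabilizers, and Proposition \ref{P:torsor} gives the first claim.

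By (Q), $H^{a,b}(\sP_r,\Z/m)=0$ for $a>2b$. The Milnor exact sequence now gives $H^{a,b}(\sU,\Z/m)=0$ for $a\geq2b+2$. By noetherian induction, $\sX$ has a finite stratification by smooth stacks with this property, and (G) gives the vanishing for $\sX$. The last claim follows from the coefficient sequences.
\end{proof}

\section{Applications to curves of genus one}\label{S:genus-one}

Let $S=\overline{\mathcal M}_{1,1}$ and let $E\to S$ be the universal curve. The stack $E$ is smooth over $k$. The smooth locus $G$ of $E\to S$ is a group scheme over $S$, and it acts on $E$ by translations \cite[II.2.7]{DR}. Two smooth points of an irreducible curve of genus one differ by a unique translation, so $\fM\simeq B_SG$. Let $\rho\colon\fM\to S$ be the structure map. It has a section $\sigma\colon S\to\fM$, which forgets the marked point.

The divisor $\fD$ is the preimage of the cusp. The inverse of the $j$-invariant is an equation for it in a neighbourhood, so its normal bundle is trivial. We have $\fD=BO_2$, where $O_2=\G_m\rtimes\Z/2$, and over the cusp $\sigma$ is induced by the inclusion $\Z/2\subset O_2$.

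Let $\chi$ be the character of $\G_m$ with $c_1(\chi)=\psi$, and let $W_j$ be the representation of $O_2$ induced from $\chi^j$. The irreducible representations of $O_2$ are $1$, the sign character $\mathrm{sgn}$, and the $W_j$ with $j\geq1$; also $W_0=1+\mathrm{sgn}$. By \cite[\S15]{Totaro},
\[
\CH^*(\fD)=\Z[c_1,c_2]/(2c_1),\qquad c_1=c_1(W_1),\quad c_2=c_2(W_1).
\]
The Hodge bundle restricts to $\mathrm{sgn}$, so $i^*\lambda=c_1$. In degrees at most $2$, classes on $\fD$ are detected by restriction to $\G_m$ and $\Z/2$. Together with the projection formula, this gives
\begin{equation}\label{E:O2}
c_1(W_j)=c_1,\qquad c_2(W_j)=j^2c_2,\qquad \nu_*\psi^n=2(-c_2)^{n/2}\quad(n\text{ even}).
\end{equation}

\subsection{A relation in $K$-theory}

For $m\geq1$, let $G$ act on $E$ through multiplication by $m$, and let
\[
\pi_m\colon C_m=[E/G]\to\fM
\]
be the resulting family of curves. The stack $C_m$ is smooth, and $C_1$ is the universal curve.

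The morphism $\pi_m$ satisfies the hypotheses of Theorem \ref{T:continuity} with $d=1$. Indeed, over a henselian local base, a family of irreducible nodal curves has a finite \'etale multisection in its smooth locus, and this is an ample divisor. So by \cite[Thm.~1.2]{DH} there is a smooth-Nisnevich covering of $\fM$ by a disjoint union of affine varieties over which $C_1$ and $C_m$ are projective. The terms of its \v{C}ech nerve are built from Isom schemes of such projective families. These are quasi-projective, being open in Hilbert schemes with a fixed Hilbert polynomial.

Let $E_0$ be the nodal cubic. Its node $o$ is the only fixed point of $\G_m$. Restriction to the node gives a ring homomorphism
\[
K_0(C_m)\to\Z[\chi^{\pm1}],\qquad y\mapsto y(o).
\]
The normal bundle of the node in $C_m$ has weights $\pm m$. So the structure sheaf $\sO_o$ of the node satisfies
\[
\sO_o(o)=w_m,\qquad\text{where}\quad w_m=(1-\chi^m)(1-\chi^{-m}).
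\]
For a projective $\G_m$-scheme $T$, we write $\int_T\colon G_0^{\G_m}(T)\to\Z[\chi^{\pm1}]$ for the equivariant Euler characteristic. By Thomason's concentration theorem \cite[Th.~2.1]{Thomason}, the vector space $G_0^{\G_m}(T)\otimes_{\Z[\chi^{\pm1}]}\Q(\chi)$ is spanned by sheaves on the reduced fixed locus.

\begin{lemma}\label{L:support}
Suppose that $y\in K_0(C_m)$ restricts to zero over $\fM^\circ$. Then $\pi_{m*}y=i_*z$ for some $z\in K_0(\fD)$ whose restriction to $\G_m$ is $y(o)/w_m$.
\end{lemma}

\begin{proof}
By the localization sequence, $y$ is the pushforward of a class $y'\in G_0^{O_2}(E_0)$. Let $z$ be its Euler characteristic. Then $\pi_{m*}y=i_*z$ and $z|_{\G_m}=\int_{E_0}y'$. The projection formula gives $y(o)=\int_{E_0}y'\cdot(\sO_o|_{E_0})$, where the restriction is derived. By concentration, multiplication by $\sO_o|_{E_0}$ agrees with multiplication by $w_m$ over $\Q(\chi)$. Hence $y(o)=w_m\cdot z|_{\G_m}$.
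\end{proof}

Over $\fM^\circ$, multiplication by $m$ defines a morphism $C_1\to C_m$, which is a torsor under $E[m]$. Take the closure of its graph in $C_1\times_\fM C_m$, and apply a resolution of singularities that commutes with smooth morphisms \cite{Wlodarczyk}. We obtain a smooth stack $Y$ with proper representable $\fM$-morphisms
\[
C_1\xleftarrow{\ b\ }Y\xrightarrow{\ f\ }C_m .
\]
The morphism $b$ is an isomorphism over $\fM^\circ$, so $Rb_*\sO_Y=\sO_{C_1}$. Put $V=[Rf_*\sO_Y]\in K_0(C_m)$.

\begin{lemma}\label{L:fejer}
We have $V(o)=w_m/w_1$.
\end{lemma}

\begin{proof}
Let $Y_0$ be the reduced fiber of $Y\to\fM$ over the nodal cubic. It is a projective $\G_m$-scheme. The perfect complexes $\alpha=Lf^*\sO_o$ and $\beta=Lb^*\sO_o$ are supported over $\fD$, so by d\'evissage they have classes $[\alpha],[\beta]\in G_0^{\G_m}(Y_0)$. The projection formula gives
\[
\int_{Y_0}[\alpha]=V(o),\qquad \int_{Y_0}[\beta]=1 .
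\]
The class of $\alpha\otimes^L\beta$ equals both $\alpha|_{Y_0}\cdot[\beta]$ and $\beta|_{Y_0}\cdot[\alpha]$. Both $f$ and $b$ send the fixed locus of $Y_0$ to the node. So by concentration $w_m[\beta]=w_1[\alpha]$ over $\Q(\chi)$. Now apply $\int_{Y_0}$.
\end{proof}

\begin{proposition}\label{P:relation}
Let $m,e\geq2$, put $u=m^2-w_m/w_1$, and put
\[
P=\frac{u^e-m^{2e-2}u}{w_m}.
\]
Then $P=\sum_jP_j\chi^j$ is a Laurent polynomial with integer coefficients and $P_{-j}=P_j$. For $0<r<e-2$ we have
\[
\sum_{j\geq1}P_j\,i_*s_r(W_j-W_0)=0\quad\text{in }\CH^{r+1}(\fM).
\]
\end{proposition}

\begin{proof}
Choose a class $R\in K_0(S)$ that extends the vector bundle $\sO_{E[m]}$ on $\mathcal M_{1,1}$, and use the same letter for its pullbacks. Then $x=R-V\in K_0(C_m)$ has rank zero, and $x(o)=u$ by Lemma \ref{L:fejer}.

Over $\fM^\circ$ the morphism $f$ is an $E[m]$-torsor, so there $V^2=RV$ and hence $x^2=Rx$. Therefore Lemma \ref{L:support} applies to $y=x^e-R^{e-1}x$. It gives $\pi_{m*}y=i_*z$ with $z|_{\G_m}=P$. This proves the first claim. It also shows that $z$ differs from
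\[
z'=\sum_{j\geq1}P_j(W_j-W_0)
\]
by a combination of $1$ and $\mathrm{sgn}$. The pushforwards of these two classes lie in $\rho^*K_0(S)$.

The class $\pi_{m*}(R^{e-1}x)=R^{e-1}(R\cdot\pi_{m*}1-\pi_{1*}1)$ also lies in $\rho^*K_0(S)$. Indeed, the cohomology sheaves of $R\pi_{m*}\sO$ are line bundles, and $G$ acts trivially on them because its generic fiber has no characters. So
\[
\pi_{m*}(x^e)=\rho^*\gamma+i_*z'\qquad\text{for some }\gamma\in K_0(S).
\]

By Theorem \ref{T:continuity}, the Chern classes $c_1,\dots,c_{e-2}$ of this sum vanish. All the $W_j$ have the same restriction to $\Z/2$, so $\sigma^*i_*z'=0$. Pulling back along $\sigma$, we see that the same Chern classes of $\gamma$ vanish. By the Whitney formula, so do those of $i_*z'$. Lemma \ref{L:RR} finishes the proof.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{P:upper}
For every even $n\geq2$ we have $N_n\xi_n=0$.
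\end{proposition}

\begin{proof}
For $r\geq1$, Waring's formula for a bundle of rank two reads
\[
s_r=\sum_{0\leq b\leq r/2}(-1)^ba_{r,b}\,c_1^{r-2b}c_2^b,\qquad a_{r,b}=\frac r{r-b}\binom{r-b}b .
\]
Note that $a_{2b,b}=2$ and $a_{2b+1,b}=2b+1$. Put $\eta_r=\sum_{0<b<r/2}a_{r,b}\,c_1^{r-2b}c_2^b$, a class killed by $2$. By \eqref{E:O2},
\[
s_r(W_j-W_0)=\begin{cases}j\eta_r&\text{if $r$ is odd},\\ j\eta_r+j^r\nu_*\psi^r&\text{if $r$ is even}.\end{cases}
\]
Put $A_r=\sum_{j\geq1}j^rP_j$. For $e>r+2$, Proposition \ref{P:relation} becomes
\begin{equation}\label{E:rel}
A_1\,i_*\eta_r=0\quad(r\text{ odd}),\qquad A_r\,\xi_r+A_1\,i_*\eta_r=0\quad(r\text{ even}).
\end{equation}

We first remove the classes $\eta_r$. Take $m=3$. Then $P(1)=-2\cdot3^{2e-3}$ and $P(-1)=2\cdot8^{e-1}-2\cdot3^{2e-2}$. So
\[
A_1\equiv\frac{P(1)-P(-1)}4\equiv1\pmod2,
\]
and $i_*\eta_r=0$ for all odd $r$. For $b\geq1$, the class $\eta_{2b+1}$ is the sum of $c_1c_2^b$ and an element of the ideal generated over $\Z[c_1]$ by the $c_1c_2^{b'}$ with $0<b'<b$. Since $c_1=i^*\lambda$, induction on $b$ and the projection formula give $i_*(c_1^ac_2^b)=0$ for all $a,b\geq1$. Hence $i_*\eta_r=0$ for all $r$. By \eqref{E:rel}, $A_n\xi_n=0$ for every $m\geq2$ and every $e>n+2$.

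To compute $A_n$, substitute $\chi=\exp t$. Then
\[
\frac1{w_1}=\frac d{dt}\,\frac1{\exp t-1}=-\frac1{t^2}+\sum_{r\geq0}\frac{B_{r+2}}{r+2}\,\frac{t^r}{r!},
\]
and therefore
\[
\frac u{w_m}=\frac{m^2}{w_m}-\frac1{w_1}=\sum_{r\geq0}(m^{r+2}-1)\frac{B_{r+2}}{r+2}\,\frac{t^r}{r!}.
\]
The series $u^e/w_m$ is divisible by $t^{2e-2}$, and the coefficient of $t^n/n!$ in $P$ is $2A_n$. Thus
\[
A_n=-m^{2e-2}\,(m^{n+2}-1)\,\frac{B_{n+2}}{2(n+2)} .
\]

It remains to find, for each prime $p$, an $m$ with $v_p(A_n)=v_p(N_n)$. For $p$ odd, let $m$ be a primitive root modulo $p^2$. If $p-1$ does not divide $n+2$, then $m^{n+2}-1$ is prime to $p$ and we are done. Otherwise $v_p(m^{n+2}-1)=1+v_p(n+2)$, while $v_p(B_{n+2})=-1$ by the von Staudt--Clausen theorem. So $v_p(A_n)=0=v_p(N_n)$. For $p=2$, take $m=3$. Then $v_2(3^{n+2}-1)=2+v_2(n+2)$ and $v_2(B_{n+2})=-1$, so $v_2(A_n)=0=v_2(N_n)$.
\end{proof}

\subsection{The lower bound}

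By von Staudt--Clausen, $N_n$ is prime to $6$. Fix a prime $\ell\geq5$. Our stacks are defined over $\Q$, so their geometric $\ell$-adic cohomology is the same over $\bar k$, $\bar\Q$ and $\C$, and it carries an action of $\mathrm{Gal}(\bar\Q/\Q)$.

Let $\sH$ be the local system on $\mathcal M_{1,1}$ with fibers $H^1(E_s,\Z_\ell)$. The fibers $BE_s$ of $\fM^\circ\to\mathcal M_{1,1}$ have cohomology $\Sym^j\sH_s$ in degree $2j$ and no odd cohomology. The stack $\mathcal M_{1,1}$ has geometric $\ell$-cohomological dimension one. So, as in \cite{Taelman}, the Leray spectral sequence gives
\[
H:=H^{2n+1}(\fM^\circ_{\bar\Q},\Z_\ell(n+1))=H^1\bigl(\mathcal M_{1,1,\bar\Q},\Sym^n\sH(n+1)\bigr)\simeq H^1(\Gamma,L).
\]
Here $\Gamma=\mathrm{SL}_2(\Z)$, and $L$ is the module of forms of degree $n$ in $\Z_\ell[X_1,X_2]$. Let $\Gamma_\infty\subset\Gamma$ be generated by the unipotent element $\tau$ that fixes $X_1$ and sends $X_2$ to $X_1+X_2$. Then $H^1(\Gamma_\infty,L)=L_{\Gamma_\infty}$, and modulo torsion this group is free on $X_2^n$. Restriction to $\Gamma_\infty$ thus defines a map
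\[
\res\colon H\to\Z_\ell .
\]
We use two known results.

\begin{itemize}
\item[(D)] The kernel of $\res$ on $H\otimes\Q$ is the parabolic cohomology. It is pure of weight $-n-1$ \cite{DeligneBourbaki,DeligneWeil}. It has a unique Hecke-stable complement, which is spanned by the Eisenstein class $\Eis_n$, normalized by $\res(\Eis_n)=1$.
\item[(H)] For $a\in\Z_\ell$, the class $a\,\Eis_n$ lies in the image of $H\to H\otimes\Q$ if and only if $N_n$ divides $a$. This is Harder's theorem \cite{Harder}; see \cite[Thm.~1.1]{BekkiSakamoto} for a complete proof. We need only the ``only if'' direction.
\end{itemize}

Since $\ell$ is odd and $n$ is even, $\nu^*$ identifies $H^{2n}(\fD_{\bar\Q},\Z_\ell(n))$ with $\Z_\ell\,\psi^n$.

\begin{lemma}\label{L:residue}
Under this identification, the Gysin boundary $\partial\colon H\to H^{2n}(\fD_{\bar\Q},\Z_\ell(n))$ is $\pm\res$. It is surjective.
\end{lemma}

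\begin{proof}
We work over $\C$. Let $\mathbb D$ be a small $q$-disc around the cusp. Tate's uniformization is a homomorphism $\mathbb D\times\C^*\to G|_{\mathbb D}$ that is an isomorphism over $q=0$. It induces a map $\mathbb D\times B\C^*\to\fM^{\mathrm{an}}$, which is transverse to $\fD$ and restricts to $\nu$ over $q=0$. So for $h\in H$, the class $\nu^*\partial h$ is the residue at $q=0$ of the pullback of $h$. By naturality of the Leray spectral sequence, this pullback is obtained by restricting $h$ to the punctured disc and applying the surjection of local systems
\[
\Sym^n\sH\to\Sym^nH^1(\C^*,\Z_\ell)=\Z_\ell .
\]
This proves the first claim.

The sequence $H^1(\Gamma,L)\to L_{\Gamma_\infty}\to L_\Gamma$ is exact. It is part of the long exact sequence for cohomology with compact supports on $\mathcal M_{1,1}$, whose $H^2_c$ is $L_\Gamma$. In $L_\Gamma$ we have
\[
X_2^n=X_1^n=(\tau-1)(X_1^{n-1}X_2)=0 .
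\]
So $X_2^n\in L_{\Gamma_\infty}$ lifts to $H$.
\end{proof}

\begin{lemma}\label{L:eisenstein}
The image $\varepsilon_\ell\in H\otimes\Q$ of any class $\varepsilon\in H^{2n+1,n+1}(\fM^\circ)$ is a multiple of $\Eis_n$.
\end{lemma}

\begin{proof}
Take the \v{C}ech nerve of a smooth covering of $\fM^\circ$ by a variety over $\Q$. The group $H$ injects into the cohomology of a sufficiently high skeleton of this nerve. The skeleton is a finite diagram of varieties, so the restriction of $\varepsilon$ to it is defined over a finitely generated subfield of $k$. Hence $\varepsilon_\ell$ is fixed by an open subgroup of $\mathrm{Gal}(\bar\Q/\Q)$.

The vectors with open stabilizer form a Hecke-stable subspace of $H\otimes\Q$. By the purity in (D), this subspace meets the parabolic cohomology trivially. So it is contained in the line spanned by $\Eis_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
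(1) By Proposition \ref{P:upper}, the order $a$ of $\xi_n$ divides $N_n$. The Gysin sequence provides a class $\varepsilon\in H^{2n+1,n+1}(\fM^\circ)$ with $\partial\varepsilon=a\,\nu_*\psi^n$. We have $\nu^*\nu_*\psi^n=2\psi^n$. So Lemmas \ref{L:residue} and \ref{L:eisenstein} give $\varepsilon_\ell=\pm2a\,\Eis_n$ for every $\ell\geq5$. By (H), $N_n$ divides $2a$ in $\Z_\ell$. Since $N_n$ is prime to $6$, we get $a=N_n$.

(2) For $\ell\geq5$ this follows from the surjectivity in Lemma \ref{L:residue}. For $\ell\leq3$ it holds because the order of $\xi_n$ is prime to $\ell$.

(3) The map $\rho^*$ is split injective, and $\CH^*(S)=\Z[\lambda]/(24\lambda^2)$ by \cite[\S5.4]{EG}. The sum is direct because $N_n$ is prime to $24$. By \eqref{E:O2}, $\lambda\xi_n=i_*(c_1\cdot\nu_*\psi^n)=0$. Finally, $\xi_n\xi_{n'}=0$ because the normal bundle of $\fD$ is trivial.
\end{proof}

\begin{remark}\label{R:Eis}
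Proposition \ref{P:upper} and Lemmas \ref{L:residue} and \ref{L:eisenstein} do not use (H). Together they produce an integral motivic class in $H^{2n+1,n+1}(\fM^\circ)$ whose realization is $\pm2N_n\,\Eis_n$. So they give a new proof of the ``if'' direction of (H), and they show that no odd denominator is lost in passing from singular to motivic cohomology.
\end{remark}

\subsection{The stack of all prestable curves}

\begin{proof}[Proof of Corollary \ref{C:irregular}]
By von Staudt--Clausen and Kummer's congruences, a prime divides some $N_n$ if and only if it is irregular. So the first claim follows from Theorem \ref{T:main}.

For the second claim, let $\fM^{\mathrm{ss}}\subset\fM_{1,0}$ be the open substack of smooth curves and cycles of rational curves. Contracting rational tails defines a retraction $\fM_{1,0}\to\fM^{\mathrm{ss}}$. (Locally on the base, add a marking on each component of the minimal subcurve of genus one, and stabilize.) It is therefore enough to treat $\fM^{\mathrm{ss}}$.

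The cycles of length $r$ form a smooth stratum of codimension $r$. It is isomorphic to $B(\G_m^r\rtimes D_r)$, where $D_r$ is dihedral of order $2r$. Let $\fM'\subset\fM^{\mathrm{ss}}$ be the complement of the strata with $r>n+1$, and put $\fD'=\fM'\smallsetminus\fM^\circ$. By (G), the stacks $\fM^{\mathrm{ss}}$ and $\fM'$ have the same motivic cohomology in weight $n+1$.

For $r\leq n+1$, the prime $p$ does not divide $2r$. So with $\Z_p$-coefficients, both the Chow ring and the geometric cohomology ring of the $r$-th stratum are the ring of $D_r$-invariants in a polynomial ring. In particular the odd cohomology vanishes. Using (G), (Q) and induction on the number of strata, we find that the realization map
\[
H^{2n+2,n+1}_{\fD'}(\fM')\otimes\Z_p\longrightarrow H^{2n+2}_{\fD'}(\fM'_{\bar\Q},\Z_p(n+1))
\]
is an isomorphism, and that its target is torsion-free of weight zero. Write $\partial'$ for the boundary maps from the cohomology of $\fM^\circ$ to these groups with supports.

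By Proposition \ref{P:upper}, there is a motivic class $\varepsilon$ on $\fM^\circ$ with $\partial\varepsilon=N_n\,\nu_*\psi^n$. By Lemma \ref{L:residue} with $\ell=p$, there is a class $h\in H$ with $\partial h=\nu_*\psi^n$. The difference $\varepsilon_p-N_nh$ is rationally parabolic, so $\partial'$ kills it by (D). Hence $\partial'\varepsilon$ is divisible by $p^v$, say
\[
\partial'\varepsilon=p^v\theta,\qquad \theta\in H^{2n+2,n+1}_{\fD'}(\fM').
\]
The image of $\theta$ in $\CH^{n+1}(\fM')$ is killed by $p^v$. Since $\CH^n(\fD)$ has no $p$-torsion, this image restricts to $(N_n/p^v)\,\xi_n$ on $\fM$. By Theorem \ref{T:main}, its order is exactly $p^v$.
\end{proof}

\end{document}
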